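\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hyp}{{\mathbb H}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\til}{\widetilde}
\newcommand{\Sb}{\overline{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\title{Cannon-Thurston Maps for Surface Groups:\\ Pleated Surfaces and Walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that a Kleinian surface group without accidental
parabolics, with or without punctures, has a Cannon-Thurston map, and hence a
locally connected limit set. This includes all groups of split geometry. The
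proof uses neither a model manifold nor quasiconvex ladders.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of Results}

Two questions about discrete actions of surface groups on $\Hyp^3$ are
discussed by Cannon and Thurston in Section 6 of \cite{CT}.

\smallskip
\noindent $\bullet 1$ Does an equivariant map $\Hyp^2\to\Hyp^3$ extend
continuously to the closed disk? Such an extension is called a
{\bf Cannon-Thurston map}.

\noindent $\bullet 2$ Is the limit set locally connected?
\smallskip

In \cite{Mj1}, Mj answered both questions positively when the quotient manifold
has a block decomposition that he calls {\em split geometry}. We give a short
proof of his theorem. Our argument never uses the block decomposition, so we
drop that hypothesis.

\head{Theorem \ref{main}:} {\em Let $S=\Hyp^2/G$ be a hyperbolic surface of
finite area. Let $\rho:G\to PSL_2({\mathbb C})$ be discrete and faithful, with
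$\rho(g)$ parabolic exactly when $g$ is, and put $M=\Hyp^3/\rho(G)$. Let
$i:S\to M$ be a continuous map inducing $\rho$. If $S$ has punctures, assume
that $i$ is proper and takes a neighborhood of each puncture into a cusp of
$M$. Then the lift $\tilde i:\Hyp^2\to\Hyp^3$ has a continuous extension
$\hat i:\D^2\to\D^3$, and the limit set of $\rho(G)$ is locally connected.}
\smallskip

This contains the main theorem of \cite{Mj1}, in both the closed and the
punctured case (Section 9 there). In the generality stated it is also due to Mj
\cite{Mj2}; our contribution is the proof. The results we quote are classical
and are listed in Section \ref{facts}. None of them concerns boundary
extensions. Section 10 of \cite{Mj1} also outlines a passage from surface groups
to pared manifolds. That is a separate combination argument, which we do not
revisit.

\subsection{History and Present State of the Problem}

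Floyd \cite{Floyd} treated geometrically finite groups, and Cannon and Thurston
\cite{CT} treated fibers of closed hyperbolic 3-manifolds. Minsky \cite{Min1}
settled closed surface groups of bounded geometry, with other proofs by Mitra
\cite{Mitra} and Klarreich \cite{Kla}. Bowditch \cite{Bow} allowed punctures,
and McMullen \cite{McM} settled punctured torus groups.

The proof for split geometry \cite{Mj1} attaches a ladder to each geodesic of
$\Hyp^2$, retracts onto the ladder in an auxiliary metric, and recovers
hyperbolic geodesics through a series of further metrics. To reach all surface
groups, \cite{Mj2} derives split geometry from the bi-Lipschitz model of Minsky
and Brock-Canary-Minsky \cite{Min2,BCM}. See \cite{Mj3} for a survey. We know of
no earlier proof of the general case that avoids the model. Dular \cite{Dular}
has recently shown that the theorem fails in high dimensions. Our proof depends
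throughout on the fact that surfaces separate $\Hyp^3$.

Several ideas below are borrowed. It is Mj's idea to follow a sequence of curves
out of an end and to control the convex hulls of the complementary subgroups.
Proposition \ref{hull} is the counterpart of his {\em graph quasiconvexity},
which is a hypothesis in \cite{Mj1}. It is proved in \cite{Mj2} using the model,
the drilling theorem and, as here, the geometry of convex hull boundaries.
Cutting $\Hyp^3$ by surfaces made of flow lines goes back to \cite{CT}, where
these lie over leaves of laminations. Related separation arguments occur in work
of Fenley \cite{Fen} and Frankel \cite{Fra} on quasigeodesic flows. Summing
Euclidean lengths in the ball is Floyd's method. Bounding diameter modulo thin
parts by area is Thurston's \cite{Th}. Brock and Bromberg \cite{BB} count short
curves in order to compare distance in $M$ with distance in the curve complex.

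\subsection{Scheme and Outline of the Paper}

Suppose that $S$ can be pushed out of both ends of $M$ so that the lifted maps
converge uniformly in the {\em Euclidean} metric of the ball. A closed geodesic
of $S$ then sweeps out a proper annulus, whose lifts we call {\em walls}. A wall
consists of a part near an axis, together with uniformly short tracks. Hence all
but finitely many walls are small. A small wall cuts off a small part of the
ball, and the theorem follows. This is Section \ref{ct}. For the fiber of a
closed 3-manifold the suspension flow provides the push, and nothing more is
needed.

In general we push $S$ through a sequence of pleated surfaces. Section
\ref{height} defines a height function on a degenerate end. Section \ref{hulls}
shows, by an area count, that the convex hull of a subsurface group never
descends far below its boundary curve. Consequently a move between neighboring
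pleated surfaces at a great height is very short. Section \ref{sequences} shows
that $O(r)$ moves suffice below height $r$, so that the moves can be summed. A
reader interested in closed surfaces may skip everything about horoballs.

\section{Preliminaries}

We identify $G$ with $\rho(G)$. Passing to a subgroup of finite index changes
neither $\tilde i$ nor the limit set, so we assume that $S$ is orientable and of
genus at least two. Lifts of maps are always the equivariant ones.

\subsection{The Ball Model}

We regard $\Hyp^3$ as the open unit ball with center $o$. Hyperbolic distance is
written $d$, while $|\cdot|$ and $\diam$ are Euclidean. The limit set of a
subgroup $H$ is $\Lambda(H)$, and its convex hull is $\CC(H)$.

The diameter of a geodesic segment is the Euclidean distance between its
endpoints. If $y$ is the point of a closed convex set $Q$ nearest to $o$, then
$Q$ lies in the half-space beyond $y$ perpendicular to $[o,y]$. This gives
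\begin{equation}\label{convex}
\diam Q\le 3(1-|y|^2).
\end{equation}

\subsection{Classical Facts}\label{facts}

A {\bf curve} is an isotopy class of essential, non-peripheral simple closed
curves on $S$. Any two curves are joined by a finite sequence of curves in which
consecutive terms are disjoint \cite{FM}.

Let $X$ be a finite-area hyperbolic structure on $S$. For $0<\eta\le1$, let
$X_0$ be the complement of the open cusps with boundary length $\eta$. Compact
geodesic laminations lie in $X_0$. The lifts of the geodesic representing a
curve $w$ cut $\til X$ into closed convex {\bf regions}. Their stabilizers are
the conjugates of the fundamental groups of the components of $S\setminus w$.

\head{(A) Margulis lemma} \cite{Th,BM}. For each $L$ there is $\ep>0$ such that
a nontrivial element of $G$ moving a point of $\Hyp^3$ by at most $\ep$ commutes
with every element moving that point by at most $L$.

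\head{(B) Short loops} (Bers' theorem and the collar lemma \cite{Bus}). There is
$L=L(S,\eta)\ge3$ such that, for every $X$, each point of $X_0$ lies on a loop
of length at most $L$ that is homotopic to a curve.

\head{(C) Pleated surfaces} \cite{Th,CEG}. A {\bf pleated surface} is a
1-Lipschitz map $f:X\to M$, inducing $\rho$, that takes the leaves of a compact
geodesic lamination to geodesics and is a totally geodesic isometric immersion
elsewhere. It {\bf realizes} the curves that are leaves, and we always require
at least one of these. Since no curve is parabolic, any two disjoint curves are
realized by a common pleated surface.

If $f$ realizes $w$ and $K$ is a region of $w$ with stabilizer $H$, then
$\tilde f(K)\subset\CC(H)$. Indeed, the leaves in $K$ stay near an $H$-orbit,
and each flat piece is the convex hull of its boundary leaves.

\head{Removing the cusps.} Let $M_0$ be $M$ without the open cusps on whose
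boundary horospheres the primitive parabolics translate by $\eta$. Fix $\eta$ so
small that these cusps are embedded, have disjoint closures, and satisfy
\[
f^{-1}(M_0)=X_0\quad\text{for every pleated surface } f .
\]
This is possible because the cusps of $X$ with boundary length $1$ are mapped
totally geodesically, while (A) and (B) keep the rest of $X$ out of sufficiently
small cusps. The preimage $E$ of $M_0$ in $\Hyp^3$ is the complement of a family
of disjoint open horoballs. For closed $S$ we have $M_0=M$ and $E=\Hyp^3$.

\head{(D) Ends} (Thurston, Bonahon \cite{Bon}). Identify $S$ with the interior
of a compact surface $\Sb$. There is a homeomorphism $M_0\cong\Sb\times\R$ for
which the inclusion $j$ of $\Sb\times\{0\}$ induces $\rho$. Each of the two ends
is either {\bf geometrically finite}, meaning that it has a neighborhood missing
the convex core, or {\bf degenerate}, meaning that the geodesics of some
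sequence of curves exit it.

We fix $p_0\in\Hyp^2$ and normalize so that $\tilde\jmath(p_0)=o$. For a pleated
surface, $f(X_0)$ is homologous rel boundary to $\Sb\times\{0\}$. Hence {\em it
meets every proper path in $M_0$ from one end to the other}.

\head{(E) Subgroups.} Finitely generated subgroups of infinite index in $G$ are
geometrically finite (the covering theorem of Thurston and Canary \cite{Can}).
Let $H$ be the stabilizer of a region. If $M$ has a degenerate end, then
$\Lambda(H)\ne\Lambda(G)$. Otherwise the convex core of $\Hyp^3/H$ would cover
that of $M$, and $G$ would be geometrically finite.

In its path metric, $\partial\CC(H)/H$ is a complete hyperbolic surface, totally
geodesic off a lamination \cite{Th,EM}. By Bers' inequality \cite{Bers} its area
is at most $4\pi(\operatorname{rank}H-1)\le4\pi|\chi(S)|$. As usual, if $\CC(H)$
lies in a plane then $\partial\CC(H)$ means its double.

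\subsection{Margulis Tubes}

Fix $L$ as in (B), and then $\ep<\eta/2$ as in (A). No parabolic moves a point
of $E$ by $\ep$ or less. A {\bf tube} is a component of the set of points of
$M_0$ lying on an essential loop of length at most $\ep$. Tubes are compact and
lift to neighborhoods of axes. By (A), distinct tubes are more than $1$ apart.

\begin{lemma}\label{axis}
There is $R$ with the following property. If a loxodromic $g\in G$ moves $x$ by
at most $2L$, then the shortest segment from $x$ to the axis of $g$ lies in a
lifted tube, apart from an initial part of length at most $R$.
\end{lemma}

\begin{proof}
If $g$ has complex length $a+i\theta$, its displacement $D$ at distance $r$ from
the axis satisfies
$\sinh^2(D/2)=\sinh^2(a/2)\cosh^2r+\sin^2(\theta/2)\sinh^2r$. Moving a distance
at least $R$ towards the axis therefore multiplies $\sinh(D/2)$ by at most
$2e^{-R}$. Take $R$ with $2e^{-R}\sinh L\le\sinh(\ep/2)$.
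\end{proof}

\section{Electric Height in a Degenerate End}\label{height}

Until Section \ref{convergence} we assume that the upper end
$\Sb\times[0,\infty)$ is degenerate. The lower end is treated symmetrically.
Constants may depend on $M$.

\head{Definition:} The {\bf height} $h(x)$ of $x\in M_0$ is the infimum, over
paths in $M_0$ from $\Sb\times(-\infty,0]$ to $x$, of the length of the part of
the path outside the tubes. We also regard $h$ as a function on $E$.
\smallskip

Clearly $h$ is constant on each tube. A geodesic excursion of length $t$ into a
horoball can be replaced by a horospherical arc of length $2\sinh(t/2)$. Since
$\sinh$ is superadditive,
\begin{equation}\label{lip}
|h(x)-h(y)|\le2\sinh\big(d(x,y)/2\big)\qquad(x,y\in M_0).
\end{equation}
In particular, points whose heights differ by at least $1$ are more than $\ep$
apart.

A compact set meets only finitely many tubes, and these are compact and
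$1$-separated. By induction on $r$, the part of $\{h\le r\}$ in
$\Sb\times[0,\infty)$ is compact. Thus $h(x)\to\infty$ exactly when $x$ exits
the upper end.

\begin{lemma}\label{line}
There is a proper path $\ell$ in $M_0$ from the lower end to the upper end,
along which $h$ is nondecreasing, with the following property. Only $O(r)$
curves are represented by loops of length at most $L$ based at points of $\ell$
with $1\le h\le r$.
\end{lemma}

\begin{proof}
Collapse the set $\{h=0\}$ to a basepoint, and each remaining tube to a point.
The result is an unbounded proper length space in which $h$ is the distance from
the basepoint. It contains a geodesic ray from the basepoint. Lift this ray to
$M_0$, crossing tubes by arbitrary arcs, and prolong it backwards within
$\{h=0\}$ to the lower end. Call the result $\ell$.

For $n\ge1$, the part of $\ell$ with $n\le h\le n+1$ is covered by at most one
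tube and two arcs of length at most $1$ in the $\ep$-thick part. By (A), the
tube accounts for at most one curve. The curves based on one of the arcs are
represented by loops of length at most $L+2$ at a single $\ep$-thick point.
Comparing volumes of balls in $\Hyp^3$ bounds the number of such loop classes.
\end{proof}

For a pleated surface $f$, let $h(f)$ be the minimum of $h$ on $f(X_0)$.

\begin{lemma}\label{osc}
There is $C_1$ such that $h\le h(f)+C_1$ on $f(X_0)$ for every pleated surface
$f$.
\end{lemma}

\begin{proof}
The values of $h\circ f$ on $X_0$ form an interval, and only countably many
numbers are heights of tubes. If the interval is longer than $k$, we can
therefore choose $k$ points of $X_0$ whose images lie outside the tubes and have
heights at least $1$ apart. These points are the centers of disjoint embedded
disks of radius $\ep/2$ in $X$. The area of $X$ bounds $k$.
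\end{proof}

Fix a pleated surface $f_0$. By (C) and the connectivity of the set of curves,
every pleated surface $f$ is joined to $f_0$ by a finite sequence in which
consecutive terms realize a common curve. We call this a {\bf walk} from $f_0$
to $f$. By Lemma \ref{osc}, the height changes by at most $C_1$ at each step of
a walk. Since the end is degenerate, there are pleated surfaces of arbitrarily
large height.

\section{Convex Hulls of Subsurface Groups}\label{hulls}

\begin{prop}\label{hull}
There is $C_2$ such that, if $f$ realizes $w$ and $H$ is the stabilizer of a
region of $w$, then $h\ge h(f)-C_2$ on $\CC(H)\cap E$.
\end{prop}

\begin{proof}
Let $K$ be the region, and write $\CC=\CC(H)$, $\Sigma=\partial\CC/H$ and
$Z=\tilde f(K\cap\til X_0)$. The set $Z$ is path connected and $H$-invariant, so
it accumulates at every point of $\Lambda(H)$. It lies in $\CC\cap E$, and
$h\ge h(f)$ on it. We shall show that a deep descent of $\CC$ forces $\Sigma$ to
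have large area.

\head{Step 1:} {\em $\CC\cap E$ is path connected.}

Let $B$ be one of the removed horoballs that meets $\CC$, and let
$y\in\CC\cap\partial B$. The closed half-space tangent to $B$ at $y$ from the
outside has some $\zeta\in\Lambda(H)$ in its closure, because $y\in\CC$. This
$\zeta$ is not the center of $B$. Follow the ray $[y,\zeta)$ until it is close
to $\zeta$, and then take a segment to a point of $Z$ close to $\zeta$. This
joins $y$ to $Z$ in $\CC\setminus B$.

So any two points of $\CC\cap\partial B$ are joined by a path in
$\CC\setminus B$. Sliding that path along geodesics towards a fixed point of
$\CC\cap B$ moves it into $\CC\cap\partial B$. Hence every excursion of a
segment of $\CC$ into a horoball can be replaced by a path in $\CC\cap E$.

\head{Step 2:} {\em Let $x\in\CC\cap E$, and let $u:Y\to M$ be a pleated surface
with $h(x)+1<h<h(f)$ on $u(Y_0)$. Then $\tilde u(\til Y_0)$ meets
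$\partial\CC$.}

We build a proper path in $M_0$ from the lower end to the upper end in three
pieces. First go up to the image of $x$, keeping $h<h(x)+1$. Next follow the
image of a path in $\CC\cap E$ from $x$ to $Z$. Finally travel in $f(X_0)$ to a
point of $\ell$, and go up $\ell$.

By (D) this path meets $u(Y_0)$. Comparing heights, only the middle piece can do
so. Thus $\tilde u(\til Y_0)$ meets $\CC$. It is not contained in $\CC$, since
it is $G$-invariant and $\Lambda(H)\neq\Lambda(G)$. Being connected, it meets
$\partial\CC$.

\head{Step 3:} {\em If $p\in\partial\CC\cap E$ and $h(p)\le h(f)-1$, then
$\Sigma$ contains an embedded disk of radius $\ep/2$ centered at a point of
height $h(p)$.}

Each component of $\partial\CC$ contains an ideal triangle, so it is not
contained in a lifted tube. If $p$ lies in such a tube, move it along
$\partial\CC$ to the boundary of the tube. This preserves its height. We may
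thus assume that no nontrivial element of $G$ moves $p$ by less than $\ep$.

If the claim fails, an essential simple loop of length less than $\ep$ passes
through the image of $p$ in $\Sigma$. Its class in $H$ is trivial. So it lifts
to an essential Jordan curve $J\subset\partial\CC$, lying in the closed ball $V$
of radius $\ep$ about $p$. By (\ref{lip}), $V$ misses the connected set
$Z\cup\Lambda(H)$.

In the Klein model, $\CC\cup\Lambda(H)$ is a compact convex body, bounded by the
sphere $\partial\CC\cup\Lambda(H)$. Project $Z\cup\Lambda(H)$ radially to this
sphere from a point interior to both $V$ and $\CC$. Since $V$ is convex, no
point outside $V$ projects into $J$. (If $\CC$ is planar, simply regard $Z$ as
lying in one sheet of the double.) Hence $\Lambda(H)$ lies in a connected subset
of the sphere that misses $J$. The other side of $J$ is then a disk in
$\partial\CC$, a contradiction.

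\head{Step 4:} {\em Counting disks.}

Suppose that $x\in\CC\cap E$ and $h(f)-h(x)\ge h(f_0)+3+k(2C_1+1)$. Choose $k$
intervals of length $2C_1$, at least $1$ apart, in
$[\,h(x)+h(f_0)+2,\ h(f)-1\,]$. Consider a walk from $f_0$ to $f$. By Lemma
\ref{osc}, each interval contains all the heights on $u(Y_0)$ for some term $u$
of the walk. Steps 2 and 3 give $k$ embedded disks of radius $\ep/2$ in
$\Sigma$. They are disjoint, because the heights of their centers differ by at
least $1$. The area bound in (E) now bounds $k$.
\end{proof}

\section{Construction of Convergent Sequences}\label{sequences}

\subsection{Neighboring Pleated Surfaces}

\head{Definitions:} Pleated surfaces $f:X\to M$ and $f':X'\to M$ are
{\bf neighbors} if some curve is realized by both, or has length at most $L$ in
both $X$ and $X'$. A geodesic segment in $\Hyp^3$ is {\bf $t$-high} if its
endpoints lie in $E$ and $h\ge t$ at all of its points in $E$.

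\begin{lemma}\label{move}
There is $C_3$ such that the following holds for neighbors $f,f'$. We have
$|h(f)-h(f')|\le C_3$. Moreover there is a marking-preserving homeomorphism
$\phi:X_0\to X_0'$ such that, for every $p\in\til X_0$, the points $\tilde f(p)$
and $\tilde f'(\tilde\phi(p))$ are joined by at most three consecutive
$(h(f)-C_3)$-high segments.
\end{lemma}

\begin{proof}
Let $w$ be the common curve, and choose $\phi$ to take the geodesic of $w$ in
$X$ to that in $X'$. Then $p$ and $\tilde\phi(p)$ lie in regions $K$ and $K'$ of
$w$ with the same stabilizer $H$. If $f$ and $f'$ realize $w$, both image points
lie in $\CC(H)\cap E$. By Proposition \ref{hull}, one segment suffices.

Suppose instead that $w$ has length at most $L$ in both. We claim that some
$g\in H$ representing a curve moves $p$ by at most $2L$. Take the loop at $p$
given by (B). If it misses the geodesic of $w$, its class will do. Otherwise $p$
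is within $L/2$ of a boundary line of $K$, and we take a generator of the
stabilizer of that line.

The axis of $g$ lies in $\CC(H)$. It also lies in $E$, since every curve is
realized by a pleated surface. By Lemma \ref{axis} and (\ref{lip}), on the
shortest segment from $\tilde f(p)$ to this axis the height, where defined,
differs from $h(\tilde f(p))$ by at most $2\sinh(R/2)$. The same construction
applies to $\tilde f'(\tilde\phi(p))$.

Let $f''$ realize $w$. Applying this estimate to a point on the geodesic of $w$,
with $g$ representing $w$, shows that $h(f)$ and $h(f')$ are both within
$C_1+2\sinh(R/2)$ of $h(f'')$. Finally join the feet of the two segments by a
segment in $\CC(H)$, and apply Proposition \ref{hull} to $f''$.
\end{proof}

\begin{lemma}\label{few}
There is an infinite sequence of pleated surfaces $f_1,f_2,\dots$, with
consecutive terms neighbors, of which only $O(r)$ have height at most $r$.
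\end{lemma}

\begin{proof}
Consider the pleated surfaces $f$ with $h(f)\ge1$. Each meets $\ell$. So by (B)
we can choose for each a curve $c(f)$, represented by a loop of length at most
$L$ in its domain whose image is based on $\ell$. By Lemmas \ref{line} and
\ref{osc}, the surfaces of height at most $r$ give only $O(r)$ different curves.
Surfaces with the same curve $c(f)$ are neighbors, so their heights differ by at
most $C_3$.

Form a graph whose vertices are these curves, joining $c(f)$ to $c(f')$ whenever
$f$ and $f'$ realize a common curve. By the preceding paragraph, it is locally
finite.

Take walks from $f_0$ to surfaces of arbitrarily large height. From each, keep
the longest final portion with all heights at least $1$. These portions begin at
height at most $\max\{h(f_0),1+C_1\}$. They therefore give paths in the graph
that start in a finite set and reach infinitely many vertices. So the graph has
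an infinite component. By K\"onig's lemma it contains an infinite path
$c_1,c_2,\dots$ with no repeated vertex.

For each $k$ choose $f_{2k-1}$ and $f_{2k}$ realizing a common curve, with
$c(f_{2k-1})=c_k$ and $c(f_{2k})=c_{k+1}$. Consecutive terms are neighbors. Each
vertex is used at most twice, which gives the count.
\end{proof}

\subsection{From Height to Euclidean Distance}

\begin{lemma}\label{chain}
Let $x$ and $x'$ be joined by consecutive segments $\sigma_1,\dots,\sigma_m$,
where $\sigma_k$ is $t_k$-high and $t_k>0$. Put $s=\sum t_k^{-6/5}$. Then
$|x-x'|\le A(s^{5/3}+s^{5/6})$ for a universal constant $A$.
\end{lemma}

\begin{proof}
Since $h(o)=0$ and $\sinh^2(d(o,y)/2)=|y|^2/(1-|y|^2)$, inequality (\ref{lip})
gives
\begin{equation}\label{floyd}
1-|y|^2\le4/h(y)^2\qquad(y\in E).
\end{equation}
Let $y_k$ be the point of $\sigma_k$ nearest to $o$. If $y_k\in E$, then
$\diam\sigma_k\le12\,t_k^{-2}$ by (\ref{convex}). As $\sum t_k^{-2}\le s^{5/3}$,
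this finishes the proof when $S$ is closed.

Otherwise $y_k$ lies in a removed horoball $B_k$, with center $\xi_k$ on the
sphere and diameter $\delta_k\le1$. Points $y\in\partial B_k$ satisfy
$1-|y|^2=(2/\delta_k-1)\,|y-\xi_k|^2$. By (\ref{floyd}), $\sigma_k$ enters and
leaves $B_k$ within $2\sqrt{\delta_k}/t_k$ of $\xi_k$. Hence
$|y_k-\xi_k|\le6\sqrt{\delta_k}/t_k$. Using $1-|y_k|^2\le2|y_k-\xi_k|$ and
(\ref{convex}), all of $\sigma_k$ lies within $42\sqrt{\delta_k}/t_k$ of
$\xi_k$.

Now travel along the segments from $x$. On reaching a segment $\sigma_k$ of the
second kind, jump by way of $\xi_k$ to the end of the last segment $\sigma_{k'}$
with $B_{k'}=B_k$. This gives
\[
|x-x'|\le12\sum_k t_k^{-2}+84\sum_{k\in I}\sqrt{\delta_k}/t_k ,
\]
where each horoball occurs at most twice among the $B_k$ with $k\in I$. The
horoballs are disjoint Euclidean balls in the unit ball, so
$\sum_{k\in I}\delta_k^3\le16$. By H\"older's inequality the last sum is at most
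$16^{1/6}s^{5/6}$.
\end{proof}

\subsection{Convergence}\label{convergence}

\begin{prop}\label{push}
For each end of $M_0$ there are maps $f_n:\Sb\to M_0$, inducing $\rho$ and
exiting that end, whose lifts converge uniformly in the Euclidean metric.
\end{prop}

\begin{proof}
Suppose that the end is degenerate, and take the sequence of Lemma \ref{few}.
Parametrize the truncated domain of $f_1$ by $\Sb$, and transport this
parametrization along the sequence by the homeomorphisms of Lemma \ref{move}.
The numbers $t_n=h(f_n)-C_3$ tend to infinity, so the surfaces exit the end.
Discard finitely many terms so that $t_n\ge1$. Only $O(r)$ of the $t_n$ are at
most $r$, and hence $\sum t_n^{-6/5}<\infty$. By Lemmas \ref{move} and
\ref{chain}, the lifts are uniformly Cauchy.

Suppose that the end is geometrically finite. Take a level surface in a
neighborhood of the end that misses the convex core. Define $f_n$ by flowing it
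for time $n$ along the geodesic rays pointing directly away from the core. The
part of a lifted ray after time $n$ is convex, and at distance at least
$n-d(o,\CC(G))$ from $o$. So the $f_n$ leave every compact set, and by
(\ref{convex}) their lifts converge uniformly.

The Busemann function of each point of $\Lambda(G)$ increases along these rays,
so they stay in $M_0$. They also avoid the convex core, which contains a pleated
surface and hence separates the two ends. Thus the $f_n$ exit the given end.
\end{proof}

\section{Cannon-Thurston Maps}\label{ct}

\subsection{Walls}

Let $f_n^{+}$ and $f_n^-$ be the sequences of Proposition \ref{push} for the two
ends. We construct an equivariant map $F:\Hyp^2\times\R\to\Hyp^3$. Put
$F(p,\pm n)=\tilde f_n^\pm(p)$ for integers $n\ge2$, and interpolate along
geodesic segments. Uniform convergence gives
\begin{equation}\label{tracks}
\sup_{p\in\Hyp^2}\ \diam F\big(\{p\}\times\pm[T,\infty)\big)\longrightarrow0
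\qquad\text{as }T\to\infty.
\end{equation}
Since the surfaces exit, it follows that $|F(p,t)|\to1$ uniformly in $p$ as
$|t|\to\infty$.

Discarding initial terms and renumbering, we may therefore assume two things:
$f_2^\pm(\Sb)\subset\Sb\times\pm[1,\infty)$, and the image of $\{|t|\ge2\}$ in
$M$ misses $\Sb\times\{0\}$. For $|t|\le1$, let $F$ be the lift of the inclusion
of $S\times[-1,1]$ in $M_0$. For $1\le|t|\le2$, use equivariant homotopies in
the preimages of $\Sb\times\pm[1,\infty)$, which are contractible. Then $F$
meets the preimage of $\Sb\times\{0\}$ only at $t=0$.

For a geodesic $\beta\subset\Hyp^2$ not through $p_0$, let $D_\beta$ be the open
half-plane bounded by $\beta$ that does not contain $p_0$. Put
\[
O_\beta=\{\,go:\ g\in G,\ gp_0\in D_\beta\,\}\subset\Hyp^3 .
\]

\begin{lemma}\label{wall}
If $\beta$ runs through distinct lifts of one closed geodesic of $S$, then
$\diam O_\beta\to0$.
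\end{lemma}

\begin{proof}
Call $W_\beta=F(\beta\times\R)$ the {\bf wall} over $\beta$. Fix $T$. By
equivariance and compactness, $F(\beta\times[-T,T])$ lies within a distance
independent of $\beta$ of the axis in $\Hyp^3$ of the stabilizer of $\beta$.
These axes are distinct lifts of one closed geodesic of $M$, so they leave every
compact set. By (\ref{convex}), $\diam F(\beta\times[-T,T])\to0$. Since $T$ is
arbitrary, (\ref{tracks}) gives $\diam W_\beta\to0$.

The map $F|_{\beta\times\R}$ is proper. Indeed, $|F|\to1$ uniformly as
$|t|\to\infty$, and the stabilizer of $\beta$ acts cocompactly on each strip
$\beta\times[-T,T]$ and properly on $\Hyp^3$.

Let $gp_0\in D_\beta$. The path $\tilde\jmath([p_0,gp_0])$ from $o$ to $go$
crosses the wall exactly once, transversely. The mod $2$ intersection number of
a path with a proper map of a plane is invariant under homotopy rel endpoints.
Hence the radial segment $[o,go]$ also meets $W_\beta$, at some point $y$. As
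$W_\beta$ accumulates on the sphere, $|go-y|\le1-|y|\le\diam W_\beta$. Therefore
$\diam O_\beta\le3\diam W_\beta$.
\end{proof}

\subsection{Proof of Theorem}

\begin{theorem}\label{main}
Let $S=\Hyp^2/G$ have finite area, and let $\rho:G\to PSL_2({\mathbb C})$ be
discrete and faithful, with $\rho(g)$ parabolic exactly when $g$ is. Let
$i:S\to M=\Hyp^3/\rho(G)$ be a continuous map inducing $\rho$. If $S$ has
punctures, assume that $i$ is proper and takes a neighborhood of each puncture
into a cusp. Then $\tilde i$ has a continuous extension $\hat i:\D^2\to\D^3$,
and $\Lambda(G)$ is locally connected.
\end{theorem}

\begin{proof}
Fix $\xi\in\partial\Hyp^2$. We first show that $go$ has a limit $\hat i(\xi)$ as
$gp_0\to\xi$. We use the fact that pairs of endpoints of axes of $G$ are dense
among pairs of points of $\partial\Hyp^2$.

\head{Case 1:} {\em $\xi$ is not a parabolic point.} The ray $[p_0,\xi)$ returns
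to some compact part of $S$ at arbitrarily late times. So there are $g_n\in G$
such that the rays $g_n^{-1}[p_0,\xi)$ converge to a complete geodesic. Choose
an axis $\beta$ crossing this geodesic transversely. For large $n$, the lines
$g_n\beta$ cross $[p_0,\xi)$ at points tending to $\xi$. Thus infinitely many of
them are distinct, and the closure of each $D_{g_n\beta}$ is a neighborhood of
$\xi$. The limit exists by Lemma \ref{wall} and Cauchy's criterion.

\head{Case 2:} {\em $\xi$ is fixed by a parabolic $P$.} Use the upper half-plane,
with $\xi=\infty$ and $P(z)=z+1$. The orbit $Gp_0$ has imaginary part at most
some $b$. Choose an axis $\beta$ bounding an open half-disk $D$ that contains
$[0,1]\times(0,b]$. The translates $P^kD$ cover the orbit, and orbit points
tending to $\xi$ lie in translates with $|k|\to\infty$. For large $|k|$ we have
$P^kD=D_{P^k\beta}$. Fix $g$ with $gp_0\in D$. Then $O_{P^k\beta}$ contains
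$P^kgo$, which tends to the fixed point of $P$ on $\partial\Hyp^3$. By Lemma
\ref{wall}, that fixed point is the required limit.

\smallskip
Now let $p_n\to\xi$ be any sequence in $\Hyp^2$. We claim that
$\tilde i(p_n)\to\hat i(\xi)$. Choose cusps of $S$ that $i$ maps into cusps of
$M$, and lift them to horodisks and horoballs. Passing to subsequences, there
are three possibilities.
\begin{enumerate}
\item The $p_n$ lie outside the horodisks. Then, for suitable $g_n$, the points
$p_n$ and $\tilde i(p_n)$ are at bounded distance from $g_np_0$ and $g_no$
respectively.
\item The $p_n$ lie in distinct translates, by elements $g_n$, of one horodisk.
The diameters of these translates and of the corresponding horoballs tend to
zero. The points $g_np_0$ and $g_no$ are at bounded hyperbolic distance from
them. Hence $g_np_0\to\xi$ and $|\tilde i(p_n)-g_no|\to0$.
\item The $p_n$ lie in one horodisk, which must be centered at $\xi$. Since
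$\tilde i$ is proper, $\tilde i(p_n)$ tends to the center of the corresponding
horoball. This is $\hat i(\xi)$ by Case 2.
\end{enumerate}
The claim follows in each case. So $\tilde i$ has a limit at every boundary
point, and these limits define a continuous extension $\hat i$.

Finally, $\hat i(\partial\Hyp^2)$ is the set of accumulation points of $Go$,
which is $\Lambda(G)$. A continuous image of a circle in a metric space is
locally connected.
\end{proof}

\end{document}
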